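\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
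\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The Capacity of a Relay Channel Need Not Be a Threshold: Failure of the Strong Converse with One Message and Three Nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the strong converse fails for the classical three-node discrete memoryless relay channel. For every $\epsilon>0$ we construct a relay channel with finite alphabets and no cost constraint whose $\epsilon$-capacity exceeds its capacity. Over the same channel, a single bit of feedback from the relay to the source in the entire block strictly increases the capacity. Both results hold under average and under maximal error probability. Our strategy uses algebraic-geometry codes, and succeeds when one quadratic equation over a large finite field has a root. To show that reliable codes cannot match its rate, we recover finite fields from the entropies of an arbitrary competing code. Strict causality then prevents the source and the relay from controlling whether the root exists.
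\end{abstract}

\section{Introduction}

The relay channel, introduced by van der Meulen~\cite{vdM}, is the smallest network in which one node assists others. A source sends a single message to a destination, while a relay, which has no message of its own, listens and transmits. Cover and El Gamal~\cite{CEG} developed the basic strategies and the cut-set upper bound. No general formula for the capacity has emerged from these bounds.

Two properties of point-to-point (P2P) channels can be stated for relay channels without knowing their capacity.
\begin{itemize}
\item {\bf Strong converse.} Capacity is a threshold. At any higher rate, the error probability of every code sequence tends to one.
\item {\bf Edge removal.} An extra link that carries a negligible number of bits has a negligible effect on capacity.
\end{itemize}
We show that both properties can fail for the relay channel.

Our starting point is the work of Bennatan, Shamai and Calderbank~\cite{BSC}. They contrasted the abrupt threshold of P2P-optimal codes with the gradual degradation of suitable structured codes, and showed that the latter can be useful at a relay that decodes only partially. Their work raises the question of how far the P2P picture survives in the presence of a relay. The thresholds in~\cite{BSC} belong to particular codes. Here we examine the threshold of the channel itself, with no restriction on the codes.

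The strong converse is known for P2P channels~\cite{Wolf}, degraded broadcast channels~\cite{AGK} and multiple-access channels~\cite{Dueck}. For relay channels, Behboodi and Piantanida~\cite{BP} and Fong and Tan~\cite{FT} proved that the error probability tends to one above the cut-set bound. This settles the cases in which that bound is tight, including degraded and semideterministic channels. To our knowledge, the general relay channel remained open.

The edge removal question is due to Ho, Effros and Jalali~\cite{HEJ}. The work closest to ours is that of Kosut and Kliewer~\cite{KK}, who related several forms of edge removal to corresponding forms of the strong converse. A bounded number of cooperation bits is known to help over some multiple-access channels~\cite{LE,NLE}. That gain, however, is confined to the maximal error criterion, and disappears under average error~\cite{NLE}. A relay channel has only one message, so the two criteria give the same capacity and a different mechanism is needed.

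In our strategy, the relay commits to a random codeword $y$ before it learns anything useful about a source codeword $x$. Together, these codewords define an element $c$ of a finite field whose size is exponential in the block length. Later in the block, the relay decodes $c$ and transmits a root of $u^2+u=c$. The existence of the root depends on one bit, the trace of $c$, and this bit decides the fate of the whole block. Fields are represented inside algebraic-geometry codes as in the multiplication algorithm of Chudnovsky and Chudnovsky~\cite{CC}. We were also guided by Kaced and Romashchenko~\cite{KR}, who used finite-field configurations to show that conditional information inequalities can be sensitive to very small amounts of dependence.

Most of our effort goes into showing that no reliable code, structured or not, attains the same rate. We design the channel so that such a code would satisfy a list of entropy bounds. The polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{GGMT} converts these bounds into approximate relations between linear codes. We then prove that the approximate relations yield exact finite fields. Finally, we apply the inner-product extractor of Chor and Goldreich~\cite{CG} in each field, at the time when the relay becomes committed in that field.

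The channel is built for this purpose. Its alphabets are very large and the gap in rate is small. We do not settle the question for the erasure relay channel of~\cite{BSC} or for Gaussian relay channels.

Sec.~\ref{sec:prelim} contains notation, the main theorem and background. Sec.~\ref{sec:ach} describes the channel and the strategy. Sec.~\ref{sec:conv} bounds the rates of reliable codes, and Sec.~\ref{sec:concl} concludes. Detailed proofs appear in the appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{General Notation}

Logarithms are to the base 2, $h_2$ is the binary entropy function, and $(a)^+=\max(a,0)$. The block length is $n$. A channel variable and the sequence of its $n$ values share the same name. We write $f_t$ for the value at time $t$, $f_{<t}$ for the earlier values, and $f_S$ for the values on a set $S$ of times. Operations on sequences are componentwise.

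The trace from a finite field of characteristic 2 to $\FF_2$ is denoted by $\Tr$. In such a field, $u^2+u=c$ has a solution if and only if $\Tr(c)=0$.

\subsection{Relay Channels and the Main Theorem}

A discrete memoryless relay channel is a transition law $p(y_{\rm d},y_{\rm r}\mid x_{\rm s},x_{\rm r})$ on finite alphabets. The source maps a uniformly distributed message to its $n$ inputs. The relay's input at time $t$ is a function of its observations before time $t$. The destination estimates the message from its own $n$ observations.

The {\it $\epsilon$-capacity} $C_\epsilon$ is the supremum of the rates that are achievable, for all large $n$, with average error probability at most $\epsilon$. The capacity is $C=\lim_{\epsilon\downarrow0}C_\epsilon$. The strong converse is the assertion that $C_\epsilon=C$ for all $\epsilon\in(0,1)$. We let $C_{\rm bit}$ be the capacity, with vanishing error probability, when the relay may also send one noiseless bit to the source at a time fixed by the code.

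\begin{theorem}\label{thm:main}
For every integer $m\ge1$ there are a discrete memoryless relay channel and a number $R^\star$ such that
\[
C<R^\star,\qquad C_{\rm bit}\ge R^\star,\qquad C_\epsilon\ge R^\star\quad\text{for all }\epsilon>2^{-m}.
\]
\end{theorem}

This is the combination of Theorems~\ref{thm:ach} and~\ref{thm:conv} below. Discarding a constant fraction of the messages gives the same statements under maximal error probability.

\subsection{Notation for Subspaces}

Let $\KK$ be a finite field of characteristic 2. Subspaces of $\KK^n$ and their dimensions are over $\FF_2$ unless stated otherwise. We identify $\FF_2$ with the span of the all-one vector. The product $\cV\cW$ is the span of all products $vw$ with $v\in\cV$ and $w\in\cW$, and $\cV^j$ is the $j$-fold product. Squaring is additive and injective, so $\cV^{[2]}=\{v^2:v\in\cV\}$ is a subspace of the same dimension as $\cV$. We put
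\[
|\cV:\cW|=\dim(\cV+\cW)-\dim\cW .
\]
Given an error parameter $r\ge1$, we write $\cV\lesssim\cW$ if $|\cV:\cW|=O(r)$, and $\cV\approx\cW$ if the reverse relation also holds. The relation $\lesssim$ is transitive and is preserved by sums, intersections, and images and preimages under linear maps. It is {\it not} preserved by products.

\subsection{Entropy and Linear Structure}

For random vectors $A,B$ over $\FF_2$, let $d[A;B]=H(A'+B')-\frac12H(A)-\frac12H(B)$, where $A',B'$ are independent copies. We use two published results.
\begin{itemize}
\item By~\cite[Theorem~1.8]{GGMT}, there is a subspace $\cC$ with $d[A;U_\cC]\le6\,d[A;B]$, where $U_\cC$ is uniform on $\cC$.
\item Let $A,B$ be jointly distributed and $Z=A+B$. By the entropic Balog--Szemer\'edi--Gowers lemma~\cite{Tao}, \cite[Lemma~A.2]{GGMT}, the average over $z$ of $d[(A|Z=z);(B|Z=z)]$ is at most
\[
\varrho=3I(A;B)+2H(Z)-H(A)-H(B).
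\]
\end{itemize}

\begin{corollary}\label{cor:pfr}
With this notation, there are subspaces $\cC_z$ such that $H(A\bmod\cC_Z\mid Z)\le12\varrho$ and $\EE\dim\cC_Z\le H(A)+12\varrho$.
\end{corollary}
\begin{proof}
We have $d[A;U_\cC]=H(A\bmod\cC)+\frac12(\dim\cC-H(A))$ and $H(A)\le\dim\cC+H(A\bmod\cC)$. Hence both $H(A\bmod\cC)$ and $\dim\cC-H(A)$ are at most $2d[A;U_\cC]$. Apply this conditionally on each value of $Z$, and average.
\end{proof}

\subsection{Algebraic-Geometry Codes}\label{sec:AG}

Elkies {\it et al.}~\cite{Elkies} proved that there is a constant $c_0>0$ such that, for every finite field $\FF_q$ and every $g$, some curve of genus $g$ over $\FF_q$ has at least $c_0g\log q$ rational points. A curve of genus $g>1$ has a place of every degree greater than $2g$~\cite[Lemma~2.1]{Elkies}.

Let $\cL(Q)$ be the Riemann--Roch space of a divisor $Q$. The following facts are standard~\cite{Sti}. The points and places in them lie outside the support of $Q$.
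\begin{enumerate}
\item[(R1)] A function in $\cL(Q)$ is determined by its values at any $\deg Q+1$ rational points.
\item[(R2)] Its values at any $\deg Q-2g+1$ rational points can be prescribed freely.
\item[(R3)] If $\deg Q-\deg\fp\ge2g-1$, evaluation at the place $\fp$ maps $\cL(Q)$ onto the residue field.
\end{enumerate}

\section{Communication Above Capacity}\label{sec:ach}

\subsection{Channel Model}\label{sec:model}

The channel rewards two things. Erasure links to the destination reward high entropy in the inputs. A further link improves whenever the relay predicts its own observations, and thereby rewards low entropy in certain functions of the inputs.

Fix $m$, and put
\[
K_0=26m+2,\qquad K=(20m+111)K_0,\qquad\delta=1/(2K).
\]
There are three further parameters, which will be taken large in this order: an integer $\ell$, an integer $L$, and a power of two $\Gamma$. Variables take values in a finite field $\KK$ of characteristic 2, specified below.

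\subsubsection{Labels}
The labels are the symbols $\sA_a$ for $2\le a\le K$, and $\sB_a$ for $3\le a\le K$. Their {\it rates} are $p(\sA_a)=a\delta$ and $p(\sB_a)=(a-2)\delta$.

\subsubsection{Data}
The source chooses a tuple $D$ consisting of:
\begin{itemize}
\item $x=(x_{\mu l})$, for $1\le\mu\le m$ and $1\le l\le\ell$, each entry with label $\sA_9$;
\item one unlabeled variable $x_0$;
\item $L$ {\it groups}, each containing three variables $b_\alpha,b'_\alpha,b''_\alpha$ with label $\alpha$, for every label $\alpha$.
\end{itemize}
The relay chooses $y=(y_1,\ldots,y_\ell)$ and $u$. We define
\begin{equation}\label{eq:chi}
z_\mu=\sum_{l=1}^\ell x_{\mu l}\,y_l,\qquad\chi=\prod_{\mu=1}^m(u^2+u+x_0+z_\mu).
\end{equation}

\subsubsection{Tests}
A {\it test} is a function of $(D,y,u)$ together with a label. Each group contributes the following tests. First, every variable of the group and every $x_{\mu l}$ is a test with its own label, and is listed 12 times. Second, $\phi+b_\alpha$ is a test with label $\alpha$ in each of the following cases, for all indices within range.
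\begin{enumerate}
\item[(T1)] $\phi\in\{b'_\alpha,b''_\alpha\}$ with any $\alpha$; or $\phi=x_{\mu l}$ with $\alpha=\sA_9$.
\item[(T2)] $\phi=b'_\beta$, where $(\beta,\alpha)$ is $(\sA_a,\sA_{a+1})$, $(\sB_a,\sB_{a+1})$ or $(\sB_a,\sA_a)$.
\item[(T3)] $\phi=b''_{\sA_a}b'_\beta$, where $(\beta,\alpha)$ is $(\sA_{a'},\sA_{a+a'})$ or $(\sB_{a'},\sB_{a+a'})$.
\item[(T4)] $\phi=f\,b'_{\sA_2}$, where $(f,\alpha)$ is $(x_{\mu l},\sA_{K_0})$, $(x_0,\sA_{K_0})$, $(u,\sA_{K_0})$, $(y_l,\sA_3)$ or $(\chi,\sB_{K_0})$.
\end{enumerate}
Let $\psi_1,\ldots,\psi_J$ be the tests of all the groups. Let $p_j\le1/2$ be the rate of the label of $\psi_j$, and let $\bar p=\sum_jp_j$.

\subsubsection{The field}
Put $\gamma=1/(8JK)$. Let $\KK_0$ be a finite field of characteristic 2 with $c_0\log|\KK_0|\ge2/\gamma$, and let $\KK$ be its extension of degree $\Gamma^{2J}$. For $1\le s\le2J$, let $\KK_s$ be the subfield with $[\KK:\KK_s]=\Gamma^s$. We write $\kappa=\log|\KK|$, and note that $\kappa\ge2J\ge L$.

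\subsubsection{Masks, questions and answers}
For each test, the source chooses a {\it mask} $M_j=(M_j^0,M_j')\in\KK\times\KK^3$, whose four entries carry the label of $\psi_j$. We put $X=(D,M_1,\ldots,M_J)$. The relay chooses {\it questions} $w=(w_1,\ldots,w_{2J})$, where $w_s$ is a $\KK_s$-linear map from $\KK^3$ to $\KK$. These maps form a $\KK$-vector space of dimension $3\Gamma^s$, in which we fix a basis. The {\it answers} are
\begin{equation}\label{eq:answers}
\Phi_{2j-1}=M_j^0+w_{2j-1}(M'_j),\qquad\Phi_{2j}=\psi_j+w_{2j}(M'_j).
\end{equation}
The relay also submits guesses $\hat\Phi_s\in\KK\cup\{\diamond\}$. We let $\rho$ be the fraction of the $2J$ guesses that are correct.

\subsubsection{Displays}
A {\it display} is a quantity that the destination observes through an erasure channel. Its {\it rate} is the probability that it is not erased. Erasures are independent across displays and of everything else. The displays are:
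\begin{itemize}
\item every labeled entry of $X$, at the rate of its label, except for $b''_{\sA_2}$ and $b''_{\sB_K}$ in each group;
\item in each group, $(b''_{\sA_2})^2+b''_{\sB_K}$, at rate $K\delta=p(\sA_2)+p(\sB_K)$;
\item each $y_l$, at rate $\delta$, and each $w_s$ (as a whole), at rate $\gamma$.
\end{itemize}
Let $V$ be the tuple of outputs of these erasure channels, and let $\Sigma$ be the sum of their capacities.

\subsubsection{Channel equations}
The source's input is $(X,T,T')$, where $T$ lies in the alphabet of $(y,w)$ and $T'$ is a bit. The relay's input is $(y,u,w,\hat\Phi)$. The outputs are
\begin{equation}\label{eq:channel}
Y_{\rm r}=(\Phi,z,N),\qquad Y_{\rm d}=(V,\;T+N,\;T'+N').
\end{equation}
Here $N$ is independent noise, uniform on the alphabet of $(y,w)$. Given the inputs, $N'$ is an independent bit with $\Pr[N'=1]\le1/2$ and entropy $1-\rho$. The last link is thus a binary symmetric channel of capacity $\rho$.

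Nothing in this definition depends on the block length. We put
\begin{equation}\label{eq:Rstar}
R^\star=\Sigma+1-\frac{2\bar p+1}{2J}.
\end{equation}

\subsection{Definition of the Strategy}

For large $n$, take a curve over $\KK_0$ of genus $g=\lfloor\gamma n\rfloor$ with distinct rational points $P_1,\ldots,P_n,P_\infty$. Let $e=\lceil(\delta+2\gamma)n\rceil$ and $e_0=\lceil3\gamma n\rceil$, and choose a place $\fp$ of degree $2e-2g-1$. This degree is odd, so $\fp$ remains a single place over $\KK$. We take Riemann--Roch spaces over $\KK$, and identify a function with its values at $P_1,\ldots,P_n$.

To the labels $\sA_a$ and $\sB_a$ we assign the codes $\cL(aeP_\infty)$ and $\cL(aeP_\infty-\fp)$, respectively. To each $y_l$ we assign $\cL(eP_\infty)$, to each coordinate of a question $\cL(e_0P_\infty)$, and to the display $(b''_{\sA_2})^2+b''_{\sB_K}$ the code $\cL(KeP_\infty)$. For each displayed $\KK$-valued sequence we fix a $\KK$-linear subcode of its code that achieves the capacity of its erasure channel. Appendix~\ref{app:ach} shows that such subcodes exist.

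Finally, fix a time $t_0$ with $10e<t_0\le11e$, and let $\cL_0=\cL(13eP_\infty-P_1-\cdots-P_{t_0})$. The words of $\cL_0$ vanish up to time $t_0$. By (R3), they take every value at $\fp$. The block occupies times $0,\ldots,n$, where time 0 serves only to deliver $N_0$ and $T_0+N_0$.

\begin{algorithm}[Root forwarding]\label{alg}$\:$
\begin{itemize}
\item {\bf Source:} Encode independent parts of the message into the displays of $X$, using their subcodes. In each group, choose $b''_{\sA_2}$ and $b''_{\sB_K}$ from their codes so as to produce the required display. Send $x_0=0$. Place further message symbols in the positions of $T$ whose noise the relay forwards, and send a coded message in $T'$.
\item {\bf Relay:}
\begin{enumerate}
\item Generate the coordinates of $(y,w)$ sequentially as words of their subcodes. If the symbol at time $t$ is not determined by the earlier ones, set it to the corresponding coordinate of $N_{t-1}$.
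\item Send $u=0$ up to time $t_0$, and then interpolate $z_1,\ldots,z_m\in\cL(10eP_\infty)$. If possible, continue with a word $u\in\cL_0$ for which $\chi(\fp)=0$. Otherwise the block fails.
\item For each answer, send $\diamond$ until enough values have been seen to interpolate it. From then on, send the interpolated values.
\end{enumerate}
\item {\bf Destination:} Decode all the displays. Read the forwarded noise symbols from $(y,w)$, and cancel them from $T+N$. Decode $T'$.
\end{itemize}
When one bit of feedback is available, the relay sends $\Tr z_1(\fp)$ to the source after time $t_0$. If the bit is 1, the source takes $x_0$ to be a fixed word of $\cL_0$ with $\Tr x_0(\fp)=1$.
\end{algorithm}

\subsection{Analysis of the Strategy}

\begin{theorem}\label{thm:ach}
Algorithm~\ref{alg} achieves rate $R^\star-o(1)$ with error probability at most $2^{-m}+o(1)$. With the bit of feedback, its error probability is $o(1)$.
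\end{theorem}

Appendix~\ref{app:ach} contains the proof. If the relay finds a root, every answer is a word of a low-rate code and can be predicted for much of the block. The link carrying $T'$ then has the capacity that the source planned for. Without feedback, the relay fails to find a root only if all $m$ traces $\Tr z_\mu(\fp)$ equal 1.

\begin{remark}
The time $t_0$ may lie anywhere in an interval of length proportional to $n$. A bounded number of evenly spaced feedback bits therefore suffices as well. Thus the channel violates even the weakest of the edge removal properties defined in~\cite{KK}.
\end{remark}

\section{Limitations of Reliable Codes}\label{sec:conv}

\begin{theorem}\label{thm:conv}
If $\ell$, $L$ and $\Gamma$ are chosen sufficiently large, in this order, then $C\le R^\star-1/(2J)$.
\end{theorem}

We consider an arbitrary code of block length $n$, and put
\[
\nu=n\kappa,\qquad\Delta=\delta\nu,\qquad r=\nu/L\ge n.
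\]
Two kinds of error terms occur. {\it The constant in $O(\nu)$ depends only on $m$. The constant in $O(r)$ may depend on $m$ and $\ell$.} Neither depends on $L$, $\Gamma$, $n$ or the code. We will derive $\ell\Delta\le O(\nu)+O(r)$, which is false for large $\ell$ and $L$.

\subsection{Entropy Bounds}

Let $E$ be the pattern of erasures. For a set $\cS$ of displays, let $F_\cS$ be their input sequences, $V_\cS$ their outputs and $\Sigma_\cS$ the sum of their capacities. Let $\Omega$ be a random variable which, together with the channel inputs, is independent of $E$. We define the {\it deficiency}
\[
\df(\cS\mid\Omega)=n\Sigma_\cS-H(V_\cS\mid E,\Omega).
\]
It is the conditional divergence of the unerased symbols from the uniform distribution. Subadditivity of entropy and data processing give the following rules.
\begin{enumerate}
\item[(D1)] Deficiency is nonnegative, and superadditive over disjoint sets of displays.
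\item[(D2)] $\df(\cS\mid\Omega)\le\df(\cS\mid\Omega,\Omega')\le\df(\cS\mid\Omega)+I(F_\cS;\Omega'\mid\Omega)$.
\item[(D3)] $H(F_\cS\mid\Omega)\ge n\Sigma_\cS-\df(\cS\mid\Omega)$.
\item[(D4)] Let $F$ be one display, with rate $p$ and alphabet size $2^k$, and let $S$ be any set of times. Then
\[
\df(F\mid\Omega)\ge p\sum_t\big(k-H(F_t\mid\Omega)\big),\qquad H(F_S\mid\Omega)\ge pk|S|-\df(F\mid\Omega).
\]
\end{enumerate}

Let $G_s=(y,u,w_1,\Phi_1,\ldots,w_s,\Phi_s)$, where every entry is a sequence of length $n$. Thus $G_0=(y,u)$. We write $G=G_{2J}$.

\begin{definition}
A code is {\it tight} if the set of all displays has deficiency at most $n$, and
\begin{equation}\label{eq:budget}
I(X;G)\le(2\bar p+m+3)\nu.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:tight}
If $C>R^\star-1/(2J)$, then a tight code exists.
\end{lemma}

Inequality~\eqref{eq:budget} limits only the total information obtained by the relay. The masks and questions turn it into a separate bound for each test. Let $X^-$ denote $X$ with the entries $x_{\mu l}$ removed.

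\begin{proposition}\label{prop:entropy}
If $\Gamma$ is sufficiently large in terms of $m,\ell,L$, then every tight code satisfies
\begin{align}
I(D;G)+I(X;y)&=O(\nu),\label{eq:leak}\\
\sum_{j=1}^J\big(H(\psi_j\mid G)-p_j\nu\big)^+&=O(\nu),\label{eq:tests}\\
H(x\mid X^-)&\ge9m\ell\Delta-O(\nu).\label{eq:fresh}
\end{align}
\end{proposition}

Both statements are proved in Appendix~\ref{app:entropy}. The main tool is resampling of the questions, in the manner of the copy argument of Zhang and Yeung~\cite{ZY}.

\subsection{Linear Structure}

The error in~\eqref{eq:tests} is shared among $L$ groups, so some group has error $O(r)$. From that group we extract a subspace $\cC_\alpha$ for each label. We abbreviate $\cA_a=\cC_{\sA_a}$ and $\cB_a=\cC_{\sB_a}$.

\begin{proposition}\label{prop:linear}
Consider a tight code satisfying \eqref{eq:leak}--\eqref{eq:fresh}. There are subspaces $\cC_\alpha\subset\KK^n$, a random variable $\Theta$ generated from $X$ and independent randomness, and a value $\theta$ of $\Theta$, with the following properties.
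\begin{enumerate}
\item[(L1)] $\dim\cC_\alpha=p(\alpha)\nu+O(r)$ and $\cA_2^{[2]}\cap\cB_K\approx0$. For all indices within range,
\[
\cA_a\lesssim\cA_{a+1},\quad\cB_a\lesssim\cB_{a+1},\quad\cB_a\lesssim\cA_a,\quad
\cA_a\cA_{a'}\lesssim\cA_{a+a'},\quad\cA_a\cB_{a'}\lesssim\cB_{a+a'}.
\]
\item[(L2)] The restriction of $\cA_2$ to any set $S$ of times has dimension at least $2\delta\kappa|S|-O(r)$.
\end{enumerate}
Furthermore, conditionally on $\Theta=\theta$:
\begin{enumerate}
\item[(L3)] $\EE\,|f\cA_2:\cC_\alpha|=O(r)$ for every pair $(f,\alpha)$ in (T4).
\item[(L4)] Each $x_{\mu l}$ lies in a fixed coset of a subspace $\tilde\cA_9\approx\cA_9$. Also $H(x\mid X^-)\ge9m\ell\Delta-O(\nu)-O(r)$ and $\df(y\mid X)=O(\nu)$.
\end{enumerate}
\end{proposition}

Appendix~\ref{app:linear} gives the proof, using lemmas from Appendix~\ref{app:products}. The way $\Theta$ is generated matters: $X$ and $N$ remain {\it exactly} independent given $\Theta=\theta$.

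\subsection{Recovery of Finite Fields}

A trace is a single bit, whereas (L1) permits errors whose dimension is linear in $n$. We therefore need an exact structure. Let $h=2m+6$.

\begin{proposition}\label{prop:fields}
Assume (L1). There are subspaces $\cU\subset\cA_2$ and $\cI\subset\cB_{K_0}$, each of codimension $O(r)$, such that $\cQ=\FF_2+\cU$ and $\cP=\cQ+\cI$ satisfy
\[
\cP\approx\cA_{K_0},\qquad\cQ^3(\FF_2+\cA_3)\lesssim\cA_9 .
\]
There are also a product $\cR=\prod_iF_i$ of finite fields of characteristic 2, with $\dim\cR=2\Delta+O(r)$, and a linear map $\pi=(\pi_i):\cP^h\to\cR$, such that
\begin{enumerate}
\item $\pi(1)=1$, and $\pi(ff')=\pi(f)\pi(f')$ whenever $f\in\cP^a$, $f'\in\cP^{a'}$ and $a+a'\le h$;
\item $\pi(\cI)=0$, $\pi(\cU^2)=\cR$, and $\pi(\cU)$ has codimension $O(r)$ in $\cR$.
\end{enumerate}
\end{proposition}

This is proved in Appendix~\ref{app:fields}. The fields may have any sizes. For example, a code made of many short blocks gives rise to many small fields.

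\subsection{The Role of Causality}

By (L3), the equation $\chi=0$ must hold in nearly all the fields $F_i$. For each field, however, there is a time at which the relay has fixed the value of $y$ in that field, while the value of $x$ is still almost uniform. Appendix~\ref{app:causal} deduces that all $m$ quadratic equations are unsolvable in a constant fraction of the fields, weighted by dimension. The outcome is the following inequality.

\begin{proposition}\label{prop:causal}
The conclusions of Propositions~\ref{prop:linear} and~\ref{prop:fields} imply $\frac3{10}\,2^{-m}\ell\Delta\le O(\nu)+O(r)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
After division by $\nu$, the last inequality reads $\frac3{10}2^{-m}\delta\ell\le c_1(m)+c_2(m,\ell)/L$. Choose $\ell$ so that the left-hand side exceeds $c_1(m)+1$. Then choose $L\ge c_2(m,\ell)$, and choose $\Gamma$ as in Proposition~\ref{prop:entropy}. With these parameters no tight code exists, and Lemma~\ref{lem:tight} gives the theorem.
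\end{proof}

\section{Conclusion}\label{sec:concl}

One message and one relay suffice to destroy the threshold behavior of capacity. For every $\epsilon>0$, there is a memoryless relay channel over which a structured code exceeds capacity and still succeeds with probability $1-\epsilon$. The residual failures resemble outages, although the channel has no slowly varying state. The state is created by the code, and one bit of feedback removes it.

The result also constrains converse proofs. Any upper bound on relay capacity that remains valid when a single feedback bit is added, as the cut-set bound does, is loose for these channels.

Our construction relies on the dependence of the relay's observation on its own input. This dependence is absent from primitive relay channels, including the erasure model of~\cite{BSC}. Whether they always obey the strong converse is a natural next question, as is the smallest alphabet size at which the strong converse can fail.

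\appendices

\section{Proof of Theorem~\ref{thm:ach}}\label{app:ach}

\subsection{The Displays}

The divisor assigned to a displayed sequence of rate $p$ has degree at least $pn+2g$. By (R2), any $\lfloor pn\rfloor$ symbols of a uniform codeword are independent and uniform. Draw $\lfloor pn-2n^{2/3}\rfloor$ generators uniformly from the code. With probability tending to one, at least $pn-n^{2/3}$ positions are unerased, and the generators are linearly independent over $\KK$ on those positions. Hence the required subcodes exist.

By (R3), $\cL(2eP_\infty)$ maps onto the residue field at $\fp$, in which every element is a square. Every word of $\cL(KeP_\infty)$ therefore has the form $(b''_{\sA_2})^2+b''_{\sB_K}$, as the algorithm requires.

Each subcode used by the relay forwards as many noise symbols as its dimension over $\KK$, from positions known in advance. The displays and $T$ thus convey $n\Sigma-o(n)$ message bits, with vanishing error probability.

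\subsection{The Predictions}

Suppose that the relay finds $u$ with $\chi(\fp)=0$. Then $\chi\in\cL(26meP_\infty-\fp)$, and inspection of the tests shows that each $\psi_j$ lies in the code of its label.

Each Riemann--Roch space used here has a basis defined over $\KK_0$. Consequently, a fixed $\KK_0$-linear map $\KK^3\to\KK$, applied at every time, sends three words of $\cL(Q)$ to a word of $\cL(Q)$. A question is a combination of such maps with coefficients in $\cL(e_0P_\infty)$. If the label of $\psi_j$ has divisor $Q$, both answers in~\eqref{eq:answers} therefore lie in $\cL(Q+e_0P_\infty)$.

For large $n$ we have $\deg Q+e_0+1\le(p_j+4K\gamma)n$. By (R1), the relay sends at most $(2\bar p+8JK\gamma)n=(2\bar p+1)n$ symbols $\diamond$, and all its other guesses are correct. So $\rho_t$ follows a fixed step function with at most $2J$ jumps, and
\[
\frac1n\sum_t\rho_t\ge1-\frac{2\bar p+1}{2J}.
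\]
The source encodes $T'$ with a capacity-achieving code on each step. The total rate is at least $R^\star-o(1)$, and the error probability exceeds the probability that no root exists by at most $o(1)$.

\subsection{Existence of a Root}

Given $y$, the bit $\Tr z_\mu(\fp)$ is an $\FF_2$-linear function of $(x_{\mu1},\ldots,x_{\mu\ell})$, which is uniform on a subspace. These $m$ bits are therefore conditionally independent, and each is zero with probability at least $1/2$. If one of them is zero, a suitable $u\in\cL_0$ exists. Thus the relay fails with probability at most $2^{-m}$. With feedback, $\Tr\big((x_0+z_1)(\fp)\big)=0$ always holds, and the relay never fails. \qed

\section{Proofs of Lemma~\ref{lem:tight} and Proposition~\ref{prop:entropy}}\label{app:entropy}

\subsection{Proof of Lemma~\ref{lem:tight}}

Let $W$ be the message. By Fano's inequality, some code has $I(W;Y_{\rm d})\ge n(R^\star-1/(2J))$. Let $d_0$ be the deficiency of all its displays, and let $\omega$ be the expected total number of incorrect guesses. Then
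\begin{align*}
H(Y_{\rm d})&\stackrel{(a)}{\le}H(E)+(n\Sigma-d_0)+H(N)+n,\\
H(Y_{\rm d}\mid W)&\stackrel{(b)}{\ge}H(E,N,N'\mid W)\stackrel{(c)}{=}H(E)+H(N)+\omega/(2J).
\end{align*}
Step (a) uses the uniformity of $N$. Step (b) holds because $(W,Y_{\rm d})$ determines $(E,N,N')$. For (c), note that $(W,N)$ determines all the inputs, and that $N'_t$ then has entropy $1-\rho_t$. Using~\eqref{eq:Rstar}, we obtain
\[
d_0+\frac\omega{2J}\le n\,\frac{2\bar p+2}{2J}\le n.
\]
The answers at time $t$ can be described by saying which guesses were incorrect and giving the missing values. Since $G$ is a function of $(\Phi,z,N)$, and $N$ is independent of $X$,
\[
I(X;G)\le H(\Phi,z\mid N)\le m\nu+2Jn+\kappa\omega\le(2\bar p+m+3)\nu.
\]
\qed

\subsection{Resampling a Question}

We turn to Proposition~\ref{prop:entropy}. Fix $s$, and let $\Omega=(X,G_{s-1})$. This is a function of $(X,y,u,w_1,\ldots,w_{s-1})$. Hence $H(\Omega)\le(n_0+6\Gamma^{s-1})\nu$, where $n_0$ is the number of entries of $(X,y,u)$ in one channel use. By (D2) and (D4),
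\[
\frac1n\sum_tH(w_{s,t}\mid\Omega)\ge(1-\eta)\,3\Gamma^s\kappa,\qquad\eta=\frac{n_0+7}{3\gamma\Gamma}.
\]
Take four copies $(w^{(i)},\Phi^{(i)})$ of $(w_s,\Phi_s)$, conditionally independent given $\Omega$. At each time, consider either of the maps
\[
(w^{(1)},w^{(2)},w^{(3)})\qquad\text{or}\qquad(w^{(1)}+w^{(4)},\,w^{(2)}+w^{(4)},\,w^{(3)}+w^{(4)})
\]
from $\KK^3$ to itself. It is a $k\times k$ matrix over $\KK_s$, with $k=3\Gamma^s$. Its entropy, averaged over time, is at least $(1-\eta)k^2\log|\KK_s|$.

There are at most $2^k|\KK_s|^{c(k-c)}$ possible kernels of dimension $c$, and hence at most $2^k|\KK_s|^{k^2-c^2}$ matrices of corank $c$. The corank itself has entropy at most $k$. It follows that the time average of $\EE(c/k)^2$ is at most $\eta+2/k$. Given these matrices and their values on $M'_j$, the remaining entropy of the sequence $M'_j$ is therefore at most $3\nu\sqrt{\eta+2/k}$. We choose $\Gamma$ so large that this is at most $\varsigma=\nu/J$ for every $s$.

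By conditional independence, for any function $D'$ of $X$,
\begin{equation}\label{eq:copy}
I(X;\,i\text{ copies}\mid G_{s-1},D')\le i\cdot I(X;G_s\mid G_{s-1},D').
\end{equation}

\subsection{Analysis of One Test}

Let $D_j=(D,M_{j+1},\ldots,M_J)$, so that $D_0=X$ and $D_J=D$. Fix $j$, and put
\[
\iota=I(X;G_{2j-1}\mid G_{2j-2}),\qquad\iota'=I(X;G_{2j}\mid G_{2j-1}).
\]
Let $\bar\iota\le\iota$ and $\bar\iota'\le\iota'$ be the same quantities with additional conditioning on $D_j$. Define $H_j$, $\lambda_j$ and $\sigma_j$ by
\[
4H_j=H(M_j\mid G_{2j-2},D_j)-\varsigma,\qquad
\lambda_j=I(D_j;G_{2j}\mid G_{2j-2})=\iota+\iota'-\bar\iota-\bar\iota',\qquad
\sigma_j=\iota+\iota'-2H_j.
\]
We apply~\eqref{eq:copy} in three ways. In each, ``determine'' means up to entropy $\varsigma$.

Four copies of question and answer $2j-1$ determine $M'_j$ through their differences, and then $M_j^0$. Without and with conditioning on $D_j$, this gives
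\begin{equation}\label{eq:one}
H(M_j\mid G_{2j-2})\le4\iota+\varsigma,\qquad H_j\le\bar\iota.
\end{equation}
Given $(G_{2j-1},D_j)$, the sequence $\psi_j$ is known. Three copies of question and answer $2j$ then determine $M'_j$, and $G_{2j-1}$ supplies $M_j^0$. Without $D_j$, four copies determine both $M_j$ and $\psi_j$. Adding the information carried by step $2j-1$, we get
\begin{equation}\label{eq:two}
4H_j\le\bar\iota+3\bar\iota',\qquad H(M_j,\psi_j\mid G_{2j-2})\le\iota+4\iota'+\varsigma.
\end{equation}
Now
\[
\sigma_j=\lambda_j+\tfrac23(\bar\iota-H_j)+\tfrac13(\bar\iota+3\bar\iota'-4H_j)
\]
is a sum of nonnegative terms. Thus $0\le\lambda_j\le\sigma_j$ and $0\le\iota-H_j\le\lambda_j+\bar\iota-H_j\le\frac32\sigma_j$. Since $H(M_j\mid G_{2j-2},\psi_j)\ge4H_j+\varsigma$, we conclude from~\eqref{eq:one} and~\eqref{eq:two} that
\begin{equation}\label{eq:local}
H(M_j\mid G_{2j-2})\le4H_j+6\sigma_j+\varsigma,\qquad
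H(\psi_j\mid G)\le\iota+4\iota'-4H_j\le H_j+4\sigma_j.
\end{equation}

\subsection{Summation over the Tests}

Put $\sigma_0=I(X;G_0)$, $\sigma=\sum_{j=0}^J\sigma_j$ and $\zeta_j=H_j-p_j\nu$. By the chain rule, \eqref{eq:budget} becomes
\begin{equation}\label{eq:sum1}
\sigma+2\sum_j\zeta_j\le(m+3)\nu.
\end{equation}
We have $H(D_{j-1}\mid G_{2j-2})=H(D_j\mid G_{2j})+\lambda_j+4H_j+\varsigma$. Summing over $j$ gives
\[
H(X)\le\sigma+4\sum_jH_j+\nu+H(D\mid G).
\]
Let $p_D$ be the sum of the rates of the labeled entries of $D$, and let $\zeta_D=H(D\mid G)-p_D\nu$. By (D3), $H(X)\ge(4\bar p+p_D)\nu-n$. Hence $-4\sum_j\zeta_j\le\sigma+\zeta_D+2\nu$. Together with~\eqref{eq:sum1}, this yields
\begin{equation}\label{eq:sum2}
\sigma\le\zeta_D+O(\nu).
\end{equation}

Next, let $\cJ$ be any set of tests, and apply the same telescoping to the masks $M_\cJ$. At step $j$, the information revealed about the later masks is at most $\lambda_j$. Using (D3) and~\eqref{eq:local},
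\begin{equation}\label{eq:masks}
4\sum_{j\in\cJ}p_j\nu-n\le H(M_\cJ)\le\sigma+\sum_{j\in\cJ}H(M_j\mid G_{2j-2})\le7\sigma+4\sum_{j\in\cJ}H_j+\nu.
\end{equation}
The choice $\cJ=\{j:\zeta_j<0\}$ gives $\sum_j(-\zeta_j)^+\le2\sigma+O(\nu)$. By~\eqref{eq:sum1}, the same bound holds for $\sum_j(\zeta_j)^+$. Let $\Xi$ be the left-hand side of~\eqref{eq:tests}. By~\eqref{eq:local}, $\Xi\le6\sigma+O(\nu)$.

Every entry of $D$ except $x_0$ is tested at least 12 times, so
\[
\zeta_D\le\nu+\Xi/12\le\sigma/2+O(\nu).
\]
Now~\eqref{eq:sum2} gives $\sigma=O(\nu)$, which proves~\eqref{eq:tests}. Also $I(X;y)\le\sigma_0$ and $I(D;G)\le\sigma_0+\sum_j\lambda_j\le\sigma$, which proves~\eqref{eq:leak}.

Finally, \eqref{eq:sum1} and~\eqref{eq:masks} bound the joint entropy of all the masks by $4\bar p\nu+O(\nu)$. By~\eqref{eq:leak} and~\eqref{eq:tests}, the entries of $D$ other than $x$ have joint entropy at most $p_D\nu-9m\ell\Delta+O(\nu)$. Subtracting both from the lower bound on $H(X)$ proves~\eqref{eq:fresh}. \qed

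\section{Products of Subspaces}\label{app:products}

The first two conclusions of the next lemma are of the type obtained by Flanders~\cite{Fla} for spaces of low-rank matrices. The third uses commutativity, and is an exact inclusion.

\begin{lemma}\label{lem:A}
Let $\cV,\cZ,\cW$ be subspaces of $\KK^n$, and let $\varrho$ be the average of $|f\cV:\cW|$ over $f\in\cZ$. There is a subspace $\cV'\subset\cV$ such that
\[
|\cV:\cV'|\le2\varrho,\qquad|\cV'\cZ:\cW|\le2\varrho,\qquad(\cV')^2\cZ\subset\cV\cW.
\]
\end{lemma}
\begin{proof}
Start with $\cV_0=\cV$ and $\cE_0=\cW$. As long as some $f_i\in\cZ$ has $f_i\cV_i\not\subset\cE_i$, put
\[
\cE_{i+1}=\cE_i+f_i\cV_i,\qquad\cV_{i+1}=\{v\in\cV_i:f_iv\in\cE_i\}.
\]
Both dimensions change by the same amount $k_i>0$. Moreover,
\[
\cV_{i+1}\cE_{i+1}\subset\cV_i\cE_i+\cV_i(f_i\cV_{i+1})\subset\cV_i\cE_i.
\]
The process ends with $\cV'$ and $\cE'$ satisfying $\cV'\cZ\subset\cE'$ and $\cV'\cE'\subset\cV\cW$. It remains to show that $\sum_ik_i\le2\varrho$.

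For linear maps $F,F'$ between the same spaces, let $\bar F'$ be the map from $\ker F$ to $\operatorname{coker}F$ induced by $F'$. Then
\[
\rk F'+\rk(F+F')\ge\rk F+2\rk\bar F'.
\]
To see this, write $F$ as an identity block padded with zeros, and pick a maximal invertible submatrix of $\bar F'$. Keep only the rows and columns of these two blocks. The Schur complements of the submatrix in $F'$ and in $F+F'$ differ by the identity, so their ranks sum to at least $\rk F$.

Let $\varrho_i$ be the average over $f\in\cZ$ of the rank of multiplication by $f$, as a map from $\cV_i$ to $\KK^n/\cE_i$. Apply the inequality with $F=f_i$, and average over $F'=f$. This gives $2\varrho_i\ge k_i+2\varrho_{i+1}$. Since $\varrho_0=\varrho$, summing over $i$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:B}
Suppose that $(\FF_2+\cV)\cZ_j\lesssim\cZ_{j+1}$ for $0\le j<q$, where $q$ is bounded. Then $\cV$ has a subspace $\cV'\approx\cV$ with $(\FF_2+\cV')^j\cZ_0\lesssim\cZ_j$ for all $j\le q$.
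\end{lemma}
\begin{proof}
We construct decreasing subspaces $\cV_j\approx\cV$ with $\cV_j^j\cZ_0\lesssim\cZ_j$, starting from $\cV_1=\cV$. Given $\cV_j$, apply Lemma~\ref{lem:A} to $(\cV_j,\;\cV_j^{j-1}\cZ_0,\;\cZ_j)$. It provides $\cV_{j+1}\approx\cV_j$ with $\cV_{j+1}^{j+1}\cZ_0\subset\cV_j\cZ_j\lesssim\cZ_{j+1}$. Take $\cV'=\cV_q$.
\end{proof}

The last lemma is a form of the known relation between the analytic rank and the slice rank of a trilinear form~\cite{AKZ,CM}. The argument follows Lampert~\cite{Lam}.

\begin{lemma}\label{lem:C}
Let $Z$ be a random element of a coset of $\cZ$, with $\dim\cZ-H(Z)=O(r)$ and $\EE\,|Z\cV:\cW|=O(r)$. Then there are subspaces $\cZ'\subset\cZ$ and $\cV'\subset\cV$, of codimension $O(r)$, with $\cZ'\cV'\lesssim\cW$.
\end{lemma}
\begin{proof}
Write $k(f)=|f\cV:\cW|$. Subtracting from $Z$ a value that minimizes $k$ at most doubles $\EE k(Z)$, so we may assume that $Z\in\cZ$. Let $2^{-a}$ be the fraction of pairs $(f,v)\in\cZ\times\cV$ with $fv\in\cW$. By Jensen's inequality,
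\[
2^{-a}=|\cZ|^{-1}\sum_{f\in\cZ}2^{-k(f)}\ge2^{H(Z)-\dim\cZ-\EE k(Z)},
\]
so $a=O(r)$.

Now choose $(f,v)$ uniformly among these pairs. Then $\EE2^{k(f)}=2^a$, so $\EE k(f)\le a$. By symmetry, the codimension of $\cZ_v=\{f\in\cZ:fv\in\cW\}$ also has mean at most $a$. Given $v$, the element $f$ is uniform on $\cZ_v$. For some $v$, therefore, the codimension of $\cZ_v$ and the average of $k$ over $\cZ_v$ are both at most $2a$. Take $\cZ'=\cZ_v$ and apply Lemma~\ref{lem:A}.
\end{proof}

\section{Proof of Proposition~\ref{prop:linear}}\label{app:linear}

\subsection{Selection of a Group}

Generate $\Theta_0$ from $D$, using independent randomness, so that $(D,\Theta_0)$ is distributed as $(D,G)$. Let $\Omega=(x,x_0,G,\Theta_0)$. By~\eqref{eq:leak},
\[
I(D;\Omega)\le(m\ell+1)\nu+2I(D;G)\le(m\ell+1)\nu+O(\nu).
\]
By (D1) and (D2), the deficiencies of the $L$ groups given $\Omega$ sum to at most $n+I(D;\Omega)$. In view of~\eqref{eq:tests}, there is a group $\bb$ such that
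\begin{equation}\label{eq:group}
\df(\bb\mid\Omega)=O(r),\qquad H(\psi_j\mid G)\le p_j\nu+O(r)\quad\text{for all its tests}.
\end{equation}
Here $\df(\bb\mid\cdot)$ refers to the displays of the group. For tests that depend only on $D$, we may replace $G$ by $\Theta_0$.

Rule (D3) bounds $H(\bb\mid\Omega)$ from below, and the tests bound the entropy of each variable from above. Hence every variable $b$ of the group, with label $\alpha$, satisfies
\begin{equation}\label{eq:indep}
H(b\mid\bb\setminus b,\ \Omega)\ge p(\alpha)\nu-O(r).
\end{equation}

\subsection{Construction of the Subspaces}

For each label, apply Corollary~\ref{cor:pfr} to $(b_\alpha,b'_\alpha)$, conditionally on each value of $\Theta_0$. By \eqref{eq:group}, \eqref{eq:indep} and (T1), the mean of $\varrho$ is $O(r)$.

Generate $\Theta_\alpha$ from $(\Theta_0,b_\alpha)$, using independent randomness, so that $(\Theta_0,b_\alpha,\Theta_\alpha)$ is distributed as $(\Theta_0,b_\alpha,b_\alpha+b'_\alpha)$. Then
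\[
I(b_\alpha;\Theta_\alpha\mid\Theta_0)=H(b_\alpha\mid\Theta_0)+H(b_\alpha+b'_\alpha\mid\Theta_0)-H(b_\alpha,b'_\alpha\mid\Theta_0)=O(r).
\]
Let $\Theta_1$ consist of $\Theta_0$ and all the $\Theta_\alpha$. We have $I(X,N;\Theta_1\mid\Theta_0)=O(r)$, so~\eqref{eq:indep} remains true with $\Theta_1$ added to the conditioning. The corollary provides subspaces $\cC_\alpha$, determined by $\Theta_1$, with
\[
H(b_\alpha\bmod\cC_\alpha\mid\Theta_1)=O(r),\qquad\EE\dim\cC_\alpha\le p(\alpha)\nu+O(r).
\]

Let $(\phi,\alpha)$ be as in (T1). With bars denoting cosets of $\cC_\alpha$, and with all entropies conditioned on $\Theta_1$,
\[
p(\alpha)\nu+O(r)\ge H(\phi+b_\alpha)\ge H(\bar\phi+\bar b_\alpha)+H(b_\alpha\mid\phi,\bar b_\alpha)
\ge H(\bar\phi)+H(b_\alpha\mid\phi)-2H(\bar b_\alpha).
\]
By~\eqref{eq:indep}, $H(\bar\phi\mid\Theta_1)=O(r)$. Let $\Theta$ consist of $\Theta_1$ and the cosets of all the variables of the group and of all the $x_{\mu l}$. Then
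\begin{equation}\label{eq:Theta}
I(X,N;\Theta\mid\Theta_0)=O(r),\qquad I(X;\Theta)\le O(\nu)+O(r),\qquad\df(\bb\mid\Omega,\Theta)=O(r).
\end{equation}
In particular, \eqref{eq:indep} also survives conditioning on $\Theta$.

For each value $\theta$, rule (D3) gives $\dim\cC_\alpha\ge H(b_\alpha\mid\Theta=\theta)\ge p(\alpha)\nu-\df(\bb\mid\Theta=\theta)$. Combined with the bound on $\EE\dim\cC_\alpha$, this gives
\begin{equation}\label{eq:dims}
\EE\,\big|\dim\cC_\alpha-p(\alpha)\nu\big|=O(r).
\end{equation}

\subsection{Relations Between the Subspaces}

If a random vector $v$ lies in a coset of $\cC$ and $F$ is a linear map, then $\dim F(\cC)\le H(Fv)+\dim\cC-H(v)$. Each test in (T2)--(T4) has the form $fb'_\beta+b_\alpha$, where $f$ is determined by $\Omega$ and the doubly primed variables. Condition on these and on $\Theta$, and take $v=(b'_\beta,b_\alpha)$. By \eqref{eq:group}, \eqref{eq:indep} and~\eqref{eq:dims}, we get $\EE\dim(f\cC_\beta+\cC_\alpha)\le p(\alpha)\nu+O(r)$. Therefore
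\begin{equation}\label{eq:ranks}
\EE\,|f\cC_\beta:\cC_\alpha|=O(r).
\end{equation}

Consider three nonnegative functions of $\theta$.
\begin{itemize}
\item The first is the sum of $\df(\bb\mid\Theta=\theta)$, the conditional versions of the left-hand sides of \eqref{eq:dims} and~\eqref{eq:ranks}, and the quantities $\dim\cC_\alpha-H(b''_\alpha\mid\Theta=\theta)$. Its mean is $O(r)$.
\item The second is $m\ell\dim\cA_9-H(x\mid X^-,\Theta=\theta)$. By \eqref{eq:fresh} and~\eqref{eq:Theta}, its mean is at most $O(\nu)+O(r)$.
\item The third is $\df(y\mid X,\Theta=\theta)$. Since $\Theta$ and $y$ are independent given $X$, its mean is $\df(y\mid X)\le n+I(X;y)=O(\nu)$.
\end{itemize}
Fix $\theta$ for which each function is at most four times its mean.

This gives (L3) and (L4). Property (L2) follows from (D4) applied to $b_{\sA_2}$. The display $(b''_{\sA_2})^2+b''_{\sB_K}$ has entropy at least $K\Delta-O(r)$ and lies in a coset of $\cA_2^{[2]}+\cB_K$, so $\cA_2^{[2]}\cap\cB_K\approx0$. The relations of (L1) that involve no product are the cases $f=1$ of~\eqref{eq:ranks}.

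For each test in (T3), Lemma~\ref{lem:C} gives the corresponding product relation, after both factors are replaced by subspaces of codimension $O(r)$. Replace each $\cC_\alpha$ by the intersection of the boundedly many subspaces of it obtained in this way. All the other properties are preserved, with $\tilde\cA_9$ equal to the original $\cA_9$. \qed

\section{Proof of Proposition~\ref{prop:fields}}\label{app:fields}

We construct a single element $c$ that annihilates all the errors, and then factor out the elements that its powers annihilate. Its role resembles that of a test element in tight closure theory~\cite{HH}. Let $d=h+4$ and $q=10d+10$, so that $K=(q+1)K_0$.

\subsection{Products of Many Factors}

We have $(\cA_2\cap\cB_{K_0})^{[2]}\subset\cA_2\cB_{K_0}\lesssim\cB_K$. Since $\cA_2^{[2]}\cap\cB_K\approx0$, it follows that $\cA_2\cap\cB_{K_0}\approx0$. Counting dimensions then gives $\cA_{K_0}\approx\cA_2+\cB_{K_0}$.

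We use Lemma~\ref{lem:B} three times. First, apply it to $\cA_2$ and the chain $\FF_2+\cA_3,\ \cA_5,\ \cA_7,\ \cA_9$. This gives $\cU_0\subset\cA_2$ with $(\FF_2+\cU_0)^3(\FF_2+\cA_3)\lesssim\cA_9$.

Second, let $\cI'=\cA_{K_0}\cap\cB_{K_0}$, and apply it to $\cU_0+\cI'$ and the chain $\cB_{K_0},\cB_{2K_0},\ldots,\cB_K$. Let $\cU_1$ and $\cI$ be the intersections of the resulting subspace with $\cU_0$ and $\cI'$, respectively. The increasing subspaces
\[
\cI_j=(\FF_2+\cU_1+\cI)^j\,\cI
\]
then satisfy $\cI_q\lesssim\cB_K$.

Third, note that $\cU_1^2\lesssim\cA_{K_0}\approx\cU_1+\cI$. So the lemma applies to $\cU_1$ and the chain $\cU_1+\cI_j$. Let $\cU\subset\cU_1$ be the result, and define $\cQ$ and $\cP$ as in the proposition. The two displayed relations of the proposition now hold. Since $\cP^j\subset\FF_2+\cQ^j\cU+\cI_j$, we also have, for $j\le q$,
\begin{equation}\label{eq:rules}
\cP^j\lesssim\cU+\cI_j,\qquad\cP\,\cI_j\subset\cI_{j+1},\qquad\cI_j^{[2]}\subset\cI_{2j+1},\qquad\cU^{[2]}\cap\cI_q\approx0.
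\end{equation}

\subsection{Exact Inclusions}

For $k\in\{2,4,8\}$, the set $\cN_{j,k}=\{f\in\cP^j:f^k\in\cI_q\}$ is a subspace. We claim that
\begin{equation}\label{eq:nil}
\cN_{j,k}\lesssim\cI_j\qquad\text{whenever }jk<q.
\end{equation}
Let $k=2$. After passing to a subspace of codimension $O(r)$, each $f\in\cN_{j,2}$ is $v+f'$ with $v\in\cU$ and $f'\in\cI_j$. Then $v^2=f^2+f'^2\in\cI_q$, which confines $v$ to a subspace of dimension $O(r)$. For larger $k$ we use induction. If $f\in\cN_{j,k}$, then $f^2\in\cN_{2j,k/2}\lesssim\cI_{2j}\subset\cI_q$. Hence $\cN_{j,k}\lesssim\cN_{j,2}$, and~\eqref{eq:nil} follows.

Let $\cZ=\{f\in\cP^d:f^8\in\cI_{q-8}\}$. Then $\cU\cZ\subset\cN_{d+1,8}\lesssim\cI_{d+1}$. Also $\cU\cP^d\lesssim\cU+\cI_{d+1}$ by~\eqref{eq:rules}. Two applications of Lemma~\ref{lem:A} give a subspace $\cU'\subset\cU$, of codimension $O(r)$, with
\begin{equation}\label{eq:exact}
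(\cU')^2\cZ\subset\cI_{d+2},\qquad(\cU')^2\cP^d\subset\cU^2+\cI_{d+2}.
\end{equation}

For $v\in\cU'$, put $c=v^2$ and $\cK_v=\{f\in\cP^{h+2}:c^2f\in\cI_{d+2}\}$. We will use the following criterion:
\begin{equation}\label{eq:crit}
f\in\cP^{h+2}\ \text{ and }\ c^if^j\in\cI_{2d+2}\ \text{ for some }0\le i,j\le8
\quad\Longrightarrow\quad f\in\cK_v.
\end{equation}
Indeed, multiplying by $c^{8-i}f^{8-j}\in\cP^{8d}$ gives $(cf)^8\in\cI_{10d+2}=\cI_{q-8}$. So $cf\in\cZ$, and~\eqref{eq:exact} gives $c^2f\in\cI_{d+2}$.

The criterion has three consequences.
\begin{enumerate}
\item[(K1)] $\cK_v$ contains $\cP^{h+2}\cap\cI_{d+2}$ and $\cP^{h+2}\cap(\cP^d\cK_v)$.
\item[(K2)] If $f\in\cP^h$ and $cf\in\cK_v$, then $f\in\cK_v$.
\item[(K3)] If $f\in\cP^2$ and $f^2\in\cK_v$, then $f\in\cK_v$.
\end{enumerate}

\subsection{The Ring}

Let $\cR=\cP^h/(\cP^h\cap\cK_v)$, and let $\pi$ be the quotient map. By (K1) and (K2), multiplication by $c$ induces an injective linear map from $\cR$ to $\cP^{h+2}/\cK_v$. By~\eqref{eq:exact} and (K1), its range lies in the image of $\cU^2$. That image is itself contained in $\cR$. Comparing dimensions gives $\pi(\cU^2)=\cR$.

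Define multiplication in $\cR$ using representatives in $\cP^2$. By (K1), it is well defined. Let $f\in\cP^a$ and $f'\in\cP^{a'}$, with $a+a'\le h$, have representatives $f_1,f_1'\in\cP^2$. Then
\[
ff'-f_1f'_1=(f-f_1)f'+f_1(f'-f'_1)\in\cK_v,
\]
again by (K1). Thus $\pi$ is multiplicative in the stated sense. Since $h\ge6$, the multiplication is associative. By (K3), $\cR$ has no nonzero nilpotent element. A finite commutative ring with this property is a product of fields.

By (K1), $\pi(\cI)=0$. Together with~\eqref{eq:rules}, (K1) also shows that $\pi(\cU)$ has codimension $O(r)$.

\subsection{Choice of $v$}

It remains to arrange that $\cU'\cap\cK_v\approx0$, for then $\dim\cR=2\Delta+O(r)$. Choose $v\in\cU'$ to minimize $\dim(\cU'\cap\cK_v)$. Let $v'\in\cU'\cap\cK_v$, so that $v^4v'\in\cI_{d+2}$.

If $f\in\cU'\cap\cK_{v+v'}$, then $(v^4+v'^4)f\in\cI_{d+2}$. Multiplying by $v^4$ gives $v^8f\in\cI_{d+6}$, so $f\in\cK_v$ by~\eqref{eq:crit}. Hence $\cU'\cap\cK_{v+v'}\subset\cU'\cap\cK_v$, and minimality forces equality.

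In particular $v'\in\cK_{v+v'}$, which gives $v'^5\in\cI_{d+2}$. Thus $\cU'\cap\cK_v\subset\cU\cap\cN_{1,8}\lesssim\cU\cap\cI_1$. The last subspace has dimension $O(r)$, because the squares of its elements lie in $\cU^{[2]}\cap\cI_q$. \qed

\section{Proof of Proposition~\ref{prop:causal}}\label{app:causal}

All probabilities and entropies in this appendix are conditioned on $\Theta=\theta$. Thus $X$ and $N$ are independent. Let $n_i=\dim F_i$.

\subsection{Values in the Fields}

Call $f\in\KK^n$ {\it regular at $i$} if $fv\in\cP^5$ for some $v\in\cU$ with $\pi_i(v)\ne0$. In that case put $f(i)=\pi_i(fv)/\pi_i(v)$, and otherwise put $f(i)=0$. If $f$ is regular at $i$, the identity $(fv)v'=(fv')v$ gives
\begin{equation}\label{eq:value}
\pi_i(fv')=f(i)\,\pi_i(v')\qquad\text{for all }v'\in\cU\text{ with }fv'\in\cP^5.
\end{equation}
In particular, $f(i)$ does not depend on the choice of $v$.

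Let $\cY=\cA_3\cap\cP$, so that $\cY\approx\cA_3$. Consider the random subspace
\[
\cG=\{v\in\cU:\ x_{\mu l}v,\ x_0v,\ uv\in\cP,\ \ y_lv\in\cY,\ \ \chi v\in\cI\ \text{ for all }\mu,l\}.
\]
By (L3), $\EE\,|\cU:\cG|=O(r)$. Call $i$ {\it good} if $\pi_i(\cG)\ne0$, and {\it bad} otherwise. The total dimension of the bad fields is at most the codimension of $\pi(\cG)$ in $\cR$. Hence
\begin{equation}\label{eq:bad}
\sum_in_i\Pr[i\text{ is bad}]=O(r).
\end{equation}

Suppose that $i$ is good, and take $v\in\cG$ with $\pi_i(v)\neq0$. By~\eqref{eq:chi},
\[
(\chi v)\,v^{2m-1}=\prod_\mu\Big((uv)^2+(uv)v+(x_0v)v+\sum_l(x_{\mu l}v)(y_lv)\Big).
\]
Both sides lie in $\cP^{2m}$, and $\pi_i$ sends the left-hand side to zero. So it sends one factor on the right to zero. Dividing that factor by $\pi_i(v)^2$ and taking the trace, we find that
\begin{equation}\label{eq:trace}
i\text{ is good}\quad\Longrightarrow\quad\Tr\sum_lx_{\mu l}(i)\,y_l(i)=\Tr x_0(i)\ \text{ for some }\mu.
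\end{equation}

\subsection{Commitment of the Relay}

Let $\cT=\FF_2+\cU\cY\subset\cP^2$. Let $\tau_i\in\{1,\ldots,n\}$ be the least time such that $\pi_i$ vanishes on all elements of $\cT$ that are zero up to and including that time. There is then $v_i\in\cT$ that is zero before time $\tau_i$ and has $\pi_i(v_i)\ne0$. (If $\tau_i=1$, take $v_i=1$.) We number the fields so that $\tau_1\le\tau_2\le\cdots$.

Suppose that $f$ and $f'$ agree up to time $\tau_i$, and that $fv,f'v'\in\cY$ for some $v,v'\in\cU$ with $\pi_i(v)\pi_i(v')\ne0$. Then $(fv)v'+(f'v')v$ belongs to $\cT$ and is zero up to time $\tau_i$. Hence $f(i)=f'(i)$. Consequently there is a function $\hat y_i\in F_i^\ell$ of $y_{\le\tau_i}$ that equals $(y_l(i))_l$ whenever $i$ is good.

We next show that $\hat y=(\hat y_i)_i$ has substantial entropy. Take a second copy of $N$, conditionally independent of the first given $(X,\hat y)$, and use primes for the corresponding run of the code. Fix $l$, and let $S$ be the set of times at which $y_l$ and $y'_l$ differ.

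For $v\in\cG\cap\cG'$, the element $(y_l+y'_l)v$ lies in $\cY$. By~\eqref{eq:value}, its image under $\pi_i$ vanishes for every $i$ that is good in both runs. Since $\cU\lesssim\cY$, we have $\dim\pi(\cY)\ge2\Delta-O(r)$, and therefore $\dim(\cY\cap\ker\pi)\le\Delta+O(r)$. Using~\eqref{eq:bad}, we obtain
\[
\EE\dim\big((y_l+y'_l)\cA_2\big)\le\Delta+O(r).
\]
The dimension on the left is that of the restriction of $\cA_2$ to $S$. By (L2), $\delta\kappa\,\EE|S|\le\Delta/2+O(r)$. Hence
\[
\df(y_l\mid X,\hat y)\stackrel{(a)}{\ge}\delta\sum_t\big(\kappa-H(y_{l,t}\mid X,\hat y)\big)
\stackrel{(b)}{\ge}\delta\big(\nu-n-\kappa\,\EE|S|\big)\ge\Delta/2-O(r).
\]
Step (a) is (D4). Step (b) is Fano's inequality, with the conditionally independent $y'_{l,t}$ as the estimate. Summing over $l$, and using (D1), (D2) and (L4), gives
\begin{equation}\label{eq:yent}
H(\hat y\mid X)\ge\ell\Delta/2-O(\nu)-O(r).
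\end{equation}

\subsection{Uncertainty About the Source}

Let $\cX=\cT\cU^2\subset\cP^4$. Proposition~\ref{prop:fields} gives $\cX\lesssim\cA_9$. Write each entry of $x$ as the sum of an element of $\cX$ and an element of a fixed complement of $\cX$. Denote the resulting decomposition by $x=\xi+x^\circ$. By (L4), $H(x^\circ)\le m\ell(9\Delta-\dim\cX)+O(r)$, and therefore
\begin{equation}\label{eq:xi}
m\ell\dim\cX-H(\xi\mid x^\circ,X^-)\le O(\nu)+O(r).
\end{equation}
The left-hand side is the conditional divergence of $\xi$ from the uniform distribution on $\cX^{m\ell}$. Define
\[
\Omega_i=\big(X^-,\,x^\circ,\,\xi_{<\tau_i},\,\pi_1(\xi),\ldots,\pi_{i-1}(\xi)\big),\qquad
\hat x_i=\pi_i(\xi)+x^\circ(i)\in(F_i^\ell)^m.
\]
If $i$ is good, the entries of $x^\circ$ are regular at $i$, and $\hat x_i=(x_{\mu l}(i))_{\mu,l}$.

The elements of $v_i\,\cU^2\subset\cX$ are zero before time $\tau_i$. Since $\pi(\cU^2)=\cR$, they include elements with any prescribed image in $F_i$ and with zero image in all the other fields. So if $\xi$ were uniform, $\pi_i(\xi)$ would be uniform given $\Omega_i$. Moreover, $\Omega_{i+1}$ determines $(\Omega_i,\pi_i(\xi))$. The chain rule for divergence, applied to~\eqref{eq:xi}, gives
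\begin{equation}\label{eq:xent}
\sum_i\big(m\ell n_i-H(\hat x_i\mid\Omega_i)\big)\le O(\nu)+O(r).
\end{equation}

By strict causality and~\eqref{eq:channel}, $y_{\le\tau_i}$ is a function of $X_{<\tau_i}$ and $N$. Thus $\hat y_i$ is a function of $(\Omega_i,N)$, while $\Omega_i$ and $\hat x_i$ are functions of $X$. It follows that $\hat x_i$ and $\hat y_i$ are independent given $\Omega_i$.

\subsection{Application of the Extractor}

We use the following version, for Shannon entropy, of the inner-product extractor~\cite{CG}.

\begin{lemma}\label{lem:ext}
Let $F$ be a finite field of characteristic 2, and let $k=\ell\dim F$. Let $A=(A_1,\ldots,A_m)\in(F^\ell)^m$ and $B\in F^\ell$ be independent. For either value of a bit $b$,
\[
k\Pr\big[\Tr\langle A_\mu,B\rangle=b\text{ for all }\mu\big]\ge2^{-m}\big(H(B)-k/10\big)-20\big(mk-H(A)\big)-50.
\]
\end{lemma}
\begin{proof}
Call a value of $B$ {\it light} if it is nonzero and has probability at most $2^{-k/10}$. Let $\omega$ be the total probability of the light values. At most $2^{k/10}+1$ values are not light, so $H(B)\le2+k/10+\omega k$.

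Let $\varphi(a)$ be the probability that $B$ is light and $\Tr\langle a_\mu,B\rangle=b$ for all $\mu$. For uniform $a$, the trace conditions for distinct nonzero values of $B$ are pairwise independent, and each has probability $2^{-m}$. So $\varphi$ has mean $2^{-m}\omega$ and variance at most $2^{-k/10}$. By Chebyshev's inequality, the set $\cS=\{a:\varphi(a)<2^{-m}\omega-2^{-k/40}\}$ has density at most $2^{-k/20}$. Consequently $H(A)\le1+mk-\Pr[A\in\cS]\,k/20$.

The lemma now follows from $\EE\varphi(A)\ge2^{-m}\omega-2^{-k/40}-\Pr[A\in\cS]$ and $k2^{-k/40}<22$.
\end{proof}

Apply Lemma~\ref{lem:ext} to $(\hat x_i,\hat y_i)$, conditionally on each value of $\Omega_i$. Take $b=1+\Tr x_0(i)$, which is determined by $\Omega_i$. By~\eqref{eq:trace}, the event in the lemma implies that $i$ is bad. We average and sum over $i$, using~\eqref{eq:xent} and
\[
\sum_iH(\hat y_i\mid\Omega_i)\ge H(\hat y\mid X),\qquad\sum_i1\le\sum_in_i=2\Delta+O(r).
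\]
Together with~\eqref{eq:yent}, this gives
\[
\ell\sum_in_i\Pr[i\text{ is bad}]\ge2^{-m}\Big(\frac{\ell\Delta}2-\frac{\ell\Delta}5\Big)-O(\nu)-O(r).
\]
The left-hand side is $O(r)$ by~\eqref{eq:bad}, which proves the proposition. \qed

\end{document}
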